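\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathscr{B}}
\newcommand{\Sg}{\mathscr{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Banach spaces of functions with small support]{Counting closed operator ideals and complemented subspaces for Banach spaces of functions with small support}
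\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46H10, 47L10; Secondary 03E05, 06E10, 46B26, 47L20}

\begin{abstract}
For infinite cardinals $\kappa\le\lambda$, let $\ell_\infty^\kappa(\lambda)$ be the space of bounded functions on $\lambda$ whose supports have cardinality at most $\kappa$. We show that the closed ideals of operators on $\ell_\infty^\kappa(\lambda)$ consist of an explicit well-ordered chain, which includes the unique maximal ideal, and of exactly $2^{2^{2^\kappa}}$ further ideals, all lying below that chain. In particular, $\B(\ell_\infty)$ has exactly $2^{2^{\fc}}$ closed ideals. We also prove that a complemented subspace of $\ell_\infty^\kappa(\lambda)$ is isomorphic either to some $\ell_\infty^\kappa(\tau)$ or to a complemented subspace of $\ell_\infty(\kappa)$, and that for every uncountable $\kappa$ there are exactly $2^{2^\kappa}$ isomorphism types of the latter kind. All results are theorems of ZFC.
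\end{abstract}

\maketitle

\section{Introduction and the main results}

This paper deals with two related questions about a Banach space $X$: what are the closed ideals of the algebra $\B(X)$ of operators on $X$, and what are the complemented subspaces of $X$? We study them for the spaces
\[ \ell_\infty^\kappa(\lambda)=\{f\in\ell_\infty(\lambda)\colon |\operatorname{supp}f|\le\kappa\}\qquad(\omega\le\kappa\le\lambda).\]
Johnson, Kania and Schechtman (\cite{jks}) treated the two ends of this scale, $\ell_\infty^c(\lambda)=\ell_\infty^\omega(\lambda)$ and $\ell_\infty(\lambda)=\ell_\infty^\lambda(\lambda)$. They proved that in both cases $\B(X)$ has a unique maximal ideal, and for $\ell_\infty^c(\lambda)$ they listed those closed ideals which contain the weakly compact operators. They regarded the lattice of closed ideals of $\B(\ell_\infty(\lambda))$ as probably intractable. Later, Johnson, Pisier and Schechtman (\cite{jps}) found a continuum of closed ideals in $\B(\ell_\infty)$; this is the best lower bound that we have found in the literature. The exact number of closed ideals is known for several separable spaces, among them $L_p$ for $1<p\ne2<\infty$, where it is $2^{\fc}$ (\cite{js}; see also \cite{fsz}).

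Our first result covers all $\kappa\le\lambda$, places no restriction on the ideals, and determines their number. Here $\Sg_E(X)$ is the set of operators on $X$ that are bounded below on no subspace isomorphic to $E$.

\begin{theorem}\label{ideals}
Let $\kappa\le\lambda$ be infinite cardinals and let $X=\ell_\infty^\kappa(\lambda)$.
\begin{enumerate}
\item[(i)] The sets $\Sg_{\ell_\infty^\kappa(\tau)}(X)$, for cardinals $\kappa\le\tau\le\lambda^+$, form a strictly increasing chain of closed ideals of $\B(X)$. The ideal $\Sg_X(X)$ consists of the operators through which $I_X$ does not factor, and it is the unique maximal ideal.
\item[(ii)] Every other closed ideal is contained in $\Sg_{\ell_\infty(\kappa)}(X)$, and there are exactly $2^{2^{2^\kappa}}$ such ideals.
\item[(iii)] If $\kappa$ is uncountable, then $2^{2^{2^\kappa}}$ of the ideals in \textup{(ii)} contain all weakly compact operators.
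\end{enumerate}
\end{theorem}

For $\kappa=\omega$ the least member of the chain is the ideal of weakly compact operators (see \cite[Section~3]{jks}), so Theorem~\ref{ideals} contains \cite[Theorems 1.1 and 1.2]{jks}. For the two spaces considered there it gives the following.

\begin{corollary}
For every infinite cardinal $\lambda$, the algebra $\B(\ell_\infty(\lambda))$ has exactly $2^{2^{2^\lambda}}$ closed ideals. For every ordinal $\alpha$, the algebra $\B(\ell_\infty^c(\omega_\alpha))$ has exactly $2^{2^{\fc}}+|\alpha|$ closed ideals. In particular, $\B(\ell_\infty)$ has exactly $2^{2^{\fc}}$ closed ideals.
\end{corollary}

We turn to complemented subspaces. Recall that $X$ is \emph{complementably homogeneous} if every copy of $X$ in $X$ contains a further copy that is complemented in $X$, and \emph{primary} if in every decomposition $X=Y\oplus Z$ one of the summands is isomorphic to $X$.

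\begin{theorem}\label{complemented}
Let $\kappa\le\lambda$ be infinite cardinals. Every complemented subspace of $\ell_\infty^\kappa(\lambda)$ is isomorphic either to $\ell_\infty^\kappa(\tau)$ for some cardinal $\kappa<\tau\le\lambda$, or to a complemented subspace of $\ell_\infty(\kappa)$. Moreover, $\ell_\infty^\kappa(\lambda)$ is primary and complementably homogeneous.
\end{theorem}

For $\kappa=\omega$ this is \cite[Theorems 1.3 and 1.4]{jks}, because by Lindenstrauss' theorem the second alternative then allows only one infinite-dimensional space. For every other $\kappa$ it allows as many spaces as cardinality permits.

\begin{theorem}\label{many}
Let $\kappa$ be an uncountable cardinal. There are $1$-injective subspaces $Y_J$ of $\ell_\infty(\kappa)$, indexed by the subsets $J$ of the cardinal $2^\kappa$, such that $Y_J$ embeds isomorphically into $Y_{J'}$ if and only if $J\subseteq J'$. Consequently, $\ell_\infty(\kappa)$ has exactly $2^{2^\kappa}$ complemented subspaces up to isomorphism.
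\end{theorem}

We count the ideals below the chain and the complemented subspaces of $\ell_\infty(\kappa)$; we do not list them.

\begin{remark*}
The description of the chain and Theorem~\ref{complemented} are obtained by adapting the method of \cite{jks}, which rests on a lemma of Rosenthal (\cite{ros1}). For recent work on factorisations of this kind see \cite{ak}. The main new work lies in the two lower bounds.

As in \cite{js}, we produce many ideals by finding operators none of which lies in the closed ideal generated by the others. On $\ell_\infty$ these are restrictions of a single operator, taking a function to its Rademacher coefficients, to $2^{\fc}$ different injective subspaces of $L_\infty$. Coefficient operators and moduli of operators were already used in \cite{jps}. The prototype for Theorem~\ref{many} is Rosenthal's theorem that $L_\infty(\{-1,1\}^{\omega_1})$ does not embed into $\ell_\infty$ (\cite{ros2}). The stationary-set and diagonal arguments in Lemma~\ref{ladders} follow the pattern of Shelah's constructions of mutually non-embeddable trees (see \cite{shelah} and the references there). That lemma also uses a family of sets in the style of Engelking and Kar\l owicz (\cite{ek}).
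\end{remark*}

\section{Preliminaries}

Scalars may be real or complex. Operators are bounded and linear, and ideals are two-sided. An operator $S$ \emph{factors through} $T$ if $S=ATB$ for some operators $A,B$. For $\Lambda\subseteq\lambda$ we denote by $P_\Lambda$ the operator of multiplication by $\one_\Lambda$. We write $\fc=2^\omega$. We shall need Rosenthal's lemma in the following form (\cite[Lemma 1.1]{ros1}).

\begin{lemma}\label{rosenthal}
Let $\Lambda$ be an infinite set and let $(\nu_\alpha)_{\alpha\in\Lambda}$ be a uniformly bounded family of positive, finitely additive measures on the power set of $\Lambda$. For each $\varepsilon>0$ there is $\Gamma\subseteq\Lambda$ such that $|\Gamma|=|\Lambda|$ and $\nu_\alpha(\Gamma\setminus\{\alpha\})<\varepsilon$ for all $\alpha\in\Gamma$.
\end{lemma}

For a Boolean algebra $\fA$, let $C(\fA)$ be the space of continuous functions on its Stone space. We identify elements of $\fA$ with clopen sets, and say that $a$ \emph{meets} $b$ if $a\cap b\ne0$. A subalgebra is \emph{dense} if every non-zero element contains a non-zero element of the subalgebra. The completion of $\fA$ is denoted by $\widehat{\fA}$. The next lemma collects standard facts; see \cite[\S11]{lacey}, \cite[\S5]{kop} and \cite[Chapter IV, \S1]{schaefer}, respectively.

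\begin{lemma}\label{standard}
Let $\fB$ be a complete Boolean algebra.
\begin{enumerate}
\item[(i)] The space $C(\fB)$ is $1$-injective.
\item[(ii)] \textup{(Sikorski)} Every homomorphism from a subalgebra of a Boolean algebra into $\fB$ extends to the whole algebra. If the subalgebra is dense and the homomorphism is injective, then so is the extension. In particular, if $\fA$ embeds into $\fB$, then $C(\widehat{\fA})$ embeds isometrically into $C(\fB)$.
\item[(iii)] Every operator $A\colon C(\fA)\to C(\fB)$ is \emph{dominated} by a positive operator $\Phi\colon C(\fA)\to C(\fB)$ with $\|\Phi\|\le2\|A\|$; that is, $|Af|\le\Phi|f|$ for all $f$.
\end{enumerate}
\end{lemma}

We also use the following facts from set theory (see \cite{cn,jech}).
\begin{itemize}
\item A \emph{$\Delta$-system} is an indexed family of sets any two of which have the same intersection, called the \emph{root}. What remains of a member after the root is removed is its \emph{petal}. An uncountable family of finite sets contains an uncountable $\Delta$-system. If $\chi^\omega=\chi$ is infinite, then a family of $\chi^+$ countable sets contains a $\Delta$-system of size $\chi^+$.
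\item For infinite $\chi$, there are $\chi$ pairwise disjoint stationary subsets of $\chi^+$ consisting of ordinals of countable cofinality.
\item A product of $2^\kappa$ finite spaces has a dense subset of cardinality at most $\kappa$.
\item An infinite cardinal $\theta$ has $2^\theta$ subsets none of which is covered by finitely many of the others. There are $2^{\fc}$ non-principal ultrafilters on $\N$.
\end{itemize}

For a set $\Gamma$, let $\mu$ be the Haar probability measure on $\{-1,1\}^\Gamma$, let $\fM(\Gamma)$ be its measure algebra, and let $r_k$ ($k\in\Gamma$) be the coordinate functions. A set \emph{depends on} $F\subseteq\Gamma$ if it is determined by the coordinates in $F$. For a non-empty finite set $I\subseteq\Gamma$ and $\gamma>0$, put
\[ r_I=\frac1{|I|}\sum_{k\in I}r_k,\qquad O(I,\gamma)=\{|r_I|>\gamma\}.\]
Chebyshev's inequality gives $\mu(O(I,\gamma))\le1/(\gamma^2|I|)$. Finally, we fix the numbers $m_1=2$, $m_{n+1}=2^{m_n^3}$ and $\varepsilon_n=2^{-m_n^2}$. They satisfy
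\begin{equation}\label{growth}
n^3m_{n-1}=o(m_n),\qquad \sum_{p>n}\frac p{m_p}=o(\varepsilon_n),\qquad m_n\varepsilon_n=o(c^{m_n})\quad\text{for every }c>0.
\end{equation}

\section{Auxiliary results}

In the first two results, $\kappa\le\lambda$ are fixed infinite cardinals. We write $X_\tau=\ell_\infty^\kappa(\tau)$, $X=X_\lambda$ and $\Sg_\tau=\Sg_{X_\tau}(X)$.

\begin{lemma}\label{diagonal}
Let $\tau\ge\kappa$, $S\in\B(X_\tau)$ and $\varepsilon>0$. If $|(S\one_{\{\alpha\}})(\alpha)|\ge\varepsilon$ for $\tau$ many $\alpha$, then $I_{X_\tau}$ factors through $S$.
\end{lemma}

\begin{proof}
Extend the functionals $f\mapsto(Sf)(\alpha)$ to $\ell_\infty(\tau)$ with the same norms, and apply Lemma~\ref{rosenthal} to their variations. We obtain a set $\Gamma$ of cardinality $\tau$ such that, on the range of $P_\Gamma$, the operator $P_\Gamma S$ is within $\varepsilon/2$ of a diagonal operator whose entries have modulus at least $\varepsilon$. It is therefore invertible on that range, which is isometric to $X_\tau$.
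\end{proof}

\begin{proposition}\label{factor}
Let $\kappa\le\tau\le\lambda^+$. For $T\in\B(X)$ consider the following conditions:
\begin{enumerate}
\item[(a)] $I_{X_\tau}$ factors through $T$;
\item[(b)] $T\notin\Sg_\tau$;
\item[(c)] $\inf\{\|T-TP_\Lambda\|\colon\Lambda\subseteq\lambda,\ |\Lambda|<\tau\}>0$.
\end{enumerate}
Then \textup{(a)} and \textup{(b)} are equivalent, and if $\tau>\kappa$ they are equivalent to \textup{(c)}. Moreover, $\Sg_\tau$ is a closed ideal.
\end{proposition}

\begin{proof}
Clearly (a) implies (b). For $\tau=\kappa$ the converse follows from the injectivity of $\ell_\infty(\kappa)$. Let $\tau>\kappa$. If (b) holds and (c) fails, then some $P_\Lambda$ with $|\Lambda|<\tau$ is bounded below on a copy of $c_0(\tau)$. This is impossible, as $c_0(\tau)$ does not embed into $\ell_\infty(\Lambda)$ (\cite[Proposition 3.4]{jks}).

Suppose that the infimum in (c) exceeds $\varepsilon>0$. A union of fewer than $\tau$ sets of cardinality at most $\kappa$ has cardinality less than $\tau$. We may therefore choose recursively disjointly supported unit vectors $f_\alpha\in X$ and points $t_\alpha\in\lambda$ ($\alpha<\tau$) with $|(Tf_\alpha)(t_\alpha)|>\varepsilon$. Since $\sum_\alpha|(Tf_\alpha)(t)|\le\|T\|$ for each $t$, the map $\alpha\mapsto t_\alpha$ is finite-to-one, and we may assume that it is injective. Define $B\colon X_\tau\to X$ by the pointwise sum $Bz=\sum_\alpha z(\alpha)f_\alpha$, and $A\colon X\to X_\tau$ by $Af=(f(t_\alpha))_{\alpha<\tau}$. Lemma~\ref{diagonal}, applied to $ATB$, gives (a).

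The set of operators failing (a) is closed and is stable under multiplication on either side. If $A(T_1+T_2)B=I_{X_\tau}$, then Lemma~\ref{diagonal} applies with $\varepsilon=1/2$ to $AT_1B$ or to $AT_2B$. So this set is stable under addition too.
\end{proof}

Both lower bounds depend on the next lemma. It selects blocks of a given sequence of sets so that a constraint on a few coordinates can exclude only a few sets of each block.

\begin{lemma}\label{blocks}
Let $D$ be a countably infinite set, and let $e_k\in\fM(\Gamma)$ $(k\in D)$ be such that $\one_{e_k}\to\varphi$ weak$^*$ in $L_\infty(\mu)$. Let $0<\delta<1$ and $E=\{\varphi\ge\delta\}$. For each $n$, let $E_n$ be a set which depends on a finite set $F_n$ and satisfies $\mu(E\triangle E_n)\le\varepsilon_n$.

Then there are sets $I_n\subseteq D$ with $|I_n|=m_n$ and the following property. Whenever $M\subseteq\Gamma$ is finite and $a$ depends on $F_n\cup M$, there is $I'\subseteq I_n$ such that $|I_n\setminus I'|\le|M|$ and
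\begin{equation}\label{steer}
\mu\Big(a\cap\bigcap_{k\in I'}e_k\Big)\ge\delta^{m_n}2^{-|M|}\mu(a\cap E)-5m_n\varepsilon_n.
\end{equation}
\end{lemma}

\begin{proof}
Fix $n$ and write $m=m_n$, $\varepsilon=\varepsilon_n$ and $H_0=F_n$. For $s=1,\dots,m$ we make the following choices. First take a new index $k_s\in D$ such that
\[\mu(c\cap e_{k_s})\ge\int_c\varphi\,d\mu-\varepsilon\]
for each of the finitely many sets $c$ depending on $H_{s-1}$. Then take a finite set $H_s\supseteq H_{s-1}$ and a set $e'_s$ depending on $H_s$ with $\mu(e_{k_s}\triangle e'_s)\le\varepsilon$. Put $I_n=\{k_1,\dots,k_m\}$.

Let $a$ and $M$ be given; we may assume that $M\cap H_0=\emptyset$. By Fubini's theorem there is $z\in\{-1,1\}^M$ for which the section $c_0$ of $a\cap E_n$ at $z$ has measure at least $\mu(a\cap E)-\varepsilon$. We regard $c_0$ as a set depending on $H_0$; it is contained in $E_n$.

Let $M_s=M\cap(H_s\setminus H_{s-1})$, and define sets $c_s$ depending on $H_s$ as follows. If $M_s=\emptyset$, put $c_s=c_{s-1}\cap e'_s$. As $c_{s-1}\subseteq E_n$, we then have
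\[\mu(c_s)\ge\int_{c_{s-1}}\varphi\,d\mu-2\varepsilon\ge\delta\mu(c_{s-1})-3\varepsilon.\]
If $M_s\ne\emptyset$, let $c_s$ consist of the points of $c_{s-1}$ that agree with $z$ on $M_s$. Then $\mu(c_s)=2^{-|M_s|}\mu(c_{s-1})$. Finally, let $c$ consist of the points of $c_m$ that agree with $z$ on $M\setminus H_m$. Thus
\[\mu(c)\ge\delta^m2^{-|M|}\mu(c_0)-3m\varepsilon.\]
The set $c$ is contained in $a$ and in each $e'_s$ with $M_s=\emptyset$. Replacing these $e'_s$ by $e_{k_s}$ costs at most $m\varepsilon$, so $I'=\{k_s\colon M_s=\emptyset\}$ satisfies \eqref{steer}.
\end{proof}

We now prepare the construction of operators on $\ell_\infty$. In the next lemma, suprema in $\fR$ need not agree with suprema in $\fM$.

\begin{lemma}\label{chain}
Suppose that a complete Boolean algebra $\fM$ is the union of an increasing, well-ordered chain of subalgebras $(\fA_\alpha)_{\alpha<\zeta}$. Then there is a subalgebra $\fR\supseteq\fA_0$ of $\fM$ which is complete as a Boolean algebra and such that, for every $\alpha$, the algebra $\fA_\alpha$ is dense in the algebra generated by $\fA_\alpha\cup\fR$.
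\end{lemma}

\begin{proof}
We arrange the completions $\widehat{\fA}_\alpha$ recursively into an increasing chain, compatibly with the inclusions between the $\fA_\alpha$. Suppose that this has been done below $\alpha$. Then $\bigcup_{\beta<\alpha}\fA_\beta$ is dense in $\bigcup_{\beta<\alpha}\widehat{\fA}_\beta$. By Lemma~\ref{standard}(ii), the inclusion of the former algebra in $\widehat{\fA}_\alpha$ extends to an embedding of the latter, which completes the step.

At the end, $\fM$ is dense in $\bigcup_{\alpha<\zeta}\widehat{\fA}_\alpha$, so the identity of $\fM$ extends to an embedding $\pi$ of this union into $\fM$. Put $\fR=\pi[\widehat{\fA}_0]$. The algebra $\pi[\widehat{\fA}_\alpha]$ contains $\fR$ and has $\fA_\alpha$ as a dense subalgebra.
\end{proof}

\begin{proposition}\label{countable}
There are $2^{\fc}$ weakly compact operators on $\ell_\infty$ none of which belongs to the closed ideal generated by the others.
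\end{proposition}

\begin{proof}
\emph{The operators.} Let $\cU$ be a non-principal ultrafilter on $\N$ and let $g\colon\N\to\omega$. Let $\fA(\cU,g)$ consist of those $a\in\fM(\omega)$ for which there are finite sets $M_n\subseteq\omega$ and sets $a_n$ depending on $[0,g(n))\cup M_n$ such that
\begin{equation}\label{approx}
\lim_{n\to\cU}\frac{|M_n|}{m_n}=0,\qquad\lim_{n\to\cU}\frac{\mu(a\triangle a_n)}{\varepsilon_n}=0.
\end{equation}
This is a subalgebra containing the clopen sets. It depends only on the class of $g$ in the linearly ordered set $\omega^{\N}/\cU$, and it increases with that class. The union over all $g$ is $\fM(\omega)$.

Choose a well-ordered cofinal subset of $\omega^{\N}/\cU$ beginning with $0$, and apply Lemma~\ref{chain} to the corresponding chain. We obtain an algebra $\fR_\cU\supseteq\fA(\cU,0)$. Let $L_\cU$ be the closed span in $L_\infty(\mu)$ of the indicators of its elements. It is isometric and order isomorphic to $C(\fR_\cU)$, hence $1$-injective. Fix an isometric embedding of $L_\infty(\mu)$ into $\ell_\infty$, and let $Q_\cU$ be a norm-one projection of $\ell_\infty$ onto $L_\cU$. Put
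\[T_\cU f=\Big(\int r_k\,Q_\cU f\,d\mu\Big)_{k<\omega}\qquad(f\in\ell_\infty).\]
This operator factors through $L_2(\mu)$, so it is weakly compact.

Suppose, towards a contradiction, that
\begin{equation}\label{close}
\Big\|T_\cU-\sum_{l=1}^NB_lT_{\cU_l}A_l\Big\|<\frac14,
\end{equation}
where all $\cU_l\ne\cU$. We may assume that $\|A_l\|\le1$. Fix $0<\delta<1/2$ with $32\delta\sum_l\|B_l\|\le1$.

\smallskip
\emph{Removing a singular part.} Let $\Phi_l\colon L_\cU\to L_{\cU_l}$ dominate the restriction of $Q_{\cU_l}A_l$ to $L_\cU$, with $\|\Phi_l\|\le2$. We regard both $\mu$ and the positive functional $\nu(f)=\sum_l\int\Phi_lf\,d\mu$ as Radon measures on the Stone space of $\fR_\cU$. Let $\nu=\nu_{\rm a}+\nu_{\rm s}$ be the Lebesgue decomposition with respect to $\mu$. By regularity there is $G\in\fR_\cU$ with $\mu(G)>3/4$ and $\nu_{\rm s}(G)<\delta^2/4$. Hence there is $\eta>0$ such that
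\begin{equation}\label{ac}
\nu(G\cap U)<\delta^2/2\qquad\text{whenever }U\in\fR_\cU\text{ and }\mu(U)<\eta.
\end{equation}

The $k$th coordinate of $T_\cU(\one_Gr_k)$ equals $\mu(G)$. By \eqref{close}, for each $k$ there is therefore an $l$ with $\|Q_{\cU_l}A_l(\one_Gr_k)\|_{L_1}\ge16\delta$. We can thus fix $l$, a unimodular scalar $\sigma\in\{\pm1,\pm\mathrm{i}\}$ and an infinite set $D\subseteq\omega$ such that the functions
\[u_k=\operatorname{Re}\big(\sigma Q_{\cU_l}A_l(\one_Gr_k)\big)\qquad(k\in D)\]
satisfy $\int u_k^+\,d\mu\ge4\delta$. As $|u_k|\le1$, the sets $e_k=\{u_k\ge2\delta\}$ have measure at least $2\delta$. Shrinking $D$, we may assume that $\one_{e_k}\to\varphi$ weak$^*$. Then $E=\{\varphi\ge\delta\}$ has measure at least $\delta$.

\smallskip
\emph{A small set with a large image.} Choose an algebra $\fA(\cU_l,g)$ in the chain that defines $\fR_{\cU_l}$, with $g$ so large that for every $n$ the set $E$ is within $\varepsilon_n/n$ in measure of a set depending on $F_n=[0,g(n))$. This is possible because the chain is cofinal and $g$ may be changed outside a member of $\cU_l$. In particular, $E\in\fA(\cU_l,g)$. Let $I_n\subseteq D$ be given by Lemma~\ref{blocks}.

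Put $\gamma=\delta/4$. Choose $\Lambda\in\cU_l\setminus\cU$ with $\min\Lambda$ so large that the set
\[U=\bigcup_{n\in\Lambda}O(I_n,\gamma)\]
has measure less than $\eta$. For $n\notin\Lambda$, approximate $U$ by the union of its terms with index less than $n$. Since $\N\setminus\Lambda\in\cU$, it follows from \eqref{growth} that $U\in\fA(\cU,0)\subseteq\fR_\cU$.

We claim that the function $v=\Phi_l\one_{G\cap U}$ is at least $\delta/2$ almost everywhere on $E$. This gives $\nu(G\cap U)\ge\delta^2/2$, contrary to \eqref{ac}, and so ends the proof.

Since $v$ is a uniform limit of $\fR_{\cU_l}$-simple functions, there is $b\in\fR_{\cU_l}$ with
\[\{v\le\delta/2\}\subseteq b\subseteq\{v<\delta\}.\]
If the claim fails, then $b$ meets $E$. By Lemma~\ref{chain}, $b\cap E$ then contains a non-zero $a\in\fA(\cU_l,g)$. Apply \eqref{steer} to sets $a_n$ approximating $a$ as in \eqref{approx}, with $\cU_l$ in place of $\cU$. In view of \eqref{growth}, we find $n\in\Lambda$ and $I'\subseteq I_n$ such that $|I'|\ge(1-\gamma)m_n$ and $a\cap\bigcap_{k\in I'}e_k$ has positive measure. Almost everywhere on this set,
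\[\frac{3\delta}2\le2\delta(1-\gamma)-\gamma\le\frac1{m_n}\sum_{k\in I_n}u_k\le\Phi_l(\one_G|r_{I_n}|)\le2\gamma+v=\frac\delta2+v.\]
Thus $v\ge\delta$ on a non-null subset of $b$, which is absurd.
\end{proof}

For the rest of this section, $\kappa$ is uncountable and $\theta=2^\kappa$. Our aim is to construct the spaces $Y_J$. Fix a set $\Theta$ of cardinality $\theta$, whose elements we call \emph{nodes}. Let $\Omega$ be the compact space of all families
\[x=\big(x(v,n,l)\colon v\in\Theta,\ n\in\N,\ 1\le l\le n\big),\qquad x(v,n,l)\in\{1,\dots,n^2\}.\]
Let $\fB$ be the completion of the free product of the algebra of clopen subsets of $\Omega$ with $\fM(\omega_1)$. The free product carries a strictly positive, finitely additive product measure. Hence $\fB$ satisfies the countable chain condition, and each of its elements is a supremum of countably many \emph{rectangles} $c\times e$, with $c\subseteq\Omega$ clopen and $e\in\fM(\omega_1)$. We identify $c$ with $c\times1$ and $e$ with $\Omega\times e$.

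An element of $\fB$ is \emph{supported} by $Z\subseteq\Theta$ if it is a supremum of rectangles whose first sides involve only nodes from $Z$. These elements form a subalgebra, which has cardinality $\fc$ when $Z$ is countable. A bijection between two sets of nodes induces an isomorphism of the corresponding subalgebras.

A \emph{ladder} is a sequence $C=(C_n)$ of clopen subsets of $\Omega$ such that $C_n$ depends on at most $n^3$ coordinates $(v,p,l)$. A sequence $V=(V_n)$ of clopen subsets of $\{-1,1\}^{\omega_1}$ is \emph{small} if $V_n$ depends on at most $nm_n$ coordinates and $\mu(V_n)=O(n/m_n)$. For such $C$ and $V$ put
\[U(C,V)=\bigvee_{n}\,(\Omega\setminus C_n)\times V_n\in\fB.\]
Suppose that a set $\cC_i$ of ladders is given for each $i<\theta$. For $J\subseteq\theta$, let $\fA_J$ be the subalgebra of $\fB$ generated by the rectangles with both sides clopen and by all $U(C,V)$ with $C\in\bigcup_{j\in J}\cC_j$ and $V$ small. Let $K_J$ be the Stone space of $\widehat{\fA}_J$, and put
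\[Y_J=C(\widehat{\fA}_J).\]
Every non-empty open subset of $K_J$ contains a non-zero element of $\fA_J$, and $K_J$ satisfies the countable chain condition. We choose the sets $\cC_i$ according to the next lemma.

\begin{lemma}\label{ladders}
There are sets of ladders $\cC_i$ $(i<\theta)$ with the following property. Let $J\subseteq\theta$ and $i\in\theta\setminus J$, let $\mathcal D\subseteq\fA_J$ be countable, and let $\Psi\colon C(\Omega)\to Y_J$ be a positive operator with $\|\Psi\|\le2$. Then there are $C\in\cC_i$ and an infinite set $\Lambda\subseteq\N$ such that:
\begin{enumerate}
\item[(i)] if $c\subseteq\Omega$ is a non-empty clopen set and $C^1,\dots,C^h\in\bigcup_{j\in J}\cC_j$, then $c\cap C^1_n\cap\dots\cap C^h_n\ne\emptyset$ for all large $n\in\Lambda$;
\item[(ii)] if $a\in\fA_J$, then for all large $n\in\Lambda$, every non-zero element of the algebra generated by $\mathcal D\cup\{a\}$ contains a point $t\in K_J$ with $(\Psi\one_{C_n})(t)\le3/n$.
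\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\theta=\fc$. Take almost disjoint infinite sets $\Lambda_i\subseteq\N$ ($i<\fc$). Let $\cC_i$ consist of the single ladder with $C_n=\emptyset$ for $n\in\Lambda_i$ and $C_n=\Omega$ otherwise. Both conclusions hold with $\Lambda=\Lambda_i$.

From now on $\theta>\fc$, and we shall take $\Lambda=\N$. Our ladders will come from sequences $s=(s_n)$, where $s_n=(v_1,\dots,v_{n^2})$ is a tuple of distinct nodes, by the formula
\[C_n=\bigcup_{l=1}^n\ \bigcap_{r=1}^{n^2}\{x\in\Omega\colon x(v_r,n,l)=r\}.\]
For such ladders (i) is automatic. Indeed, if $n\ge h$ and $c$ involves no coordinate of the form $(v,n,l)$, we can use a different $l$ for each of the $h$ ladders.

\smallskip
\emph{A reduction of \textup{(ii)}.} Let $J,i,\mathcal D,\Psi$ be given. For each node $v$ and each $n$, choose a maximal antichain $\{q_{v,n,p}\colon p\in\N\}$ in $\fA_J$, listed with repetitions if necessary, such that on each $q_{v,n,p}$ each of the functions
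\[f_{v,n,l,r}=\Psi\one_{\{x\colon x(v,n,l)=r\}}\qquad(l\le n,\ r\le n^2)\]
is within $1/(2n^2)$ of a rational constant. Fix these constants. Let $Z_v$ be a countable set of nodes that contains $v$ and supports all the $q_{v,n,p}$. Fix also a countable set of nodes supporting all elements of $\mathcal D$. Call an infinite set $H$ of nodes \emph{homogeneous} if:
\begin{itemize}
\item $(Z_v)_{v\in H}$ is a $\Delta$-system, and each petal $N_v$ contains $v$ and misses the support of $\mathcal D$;
\item for $v,v'\in H$, some bijection $Z_v\to Z_{v'}$ fixes the root pointwise and carries $q_{v,n,p}$ to $q_{v',n,p}$ for all $n,p$;
\item the constant attached to $(v,n,p,l,r)$ does not depend on $v\in H$.
\end{itemize}
If $\chi^\omega=\chi$ is infinite, then every set of $\chi^+$ nodes has a homogeneous subset of size $\chi^+$. To see this, pass to a $\Delta$-system and discard countably many nodes to obtain the first condition. The other two conditions divide the remaining nodes into at most $\fc\le\chi$ classes.

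Suppose that each tuple $s_n$ is taken from a homogeneous set, and let $N(s_n)$ be the union of the petals of its entries. We claim that (ii) follows from the condition
\begin{equation}\label{avoid}
\parbox{0.82\textwidth}{if $Z$ is a finite set of nodes, or the set of nodes of a sequence defining a ladder in $\bigcup_{j\ne i}\cC_j$, then $Z\cap N(s_n)=\emptyset$ for all large $n$.}
\end{equation}
Indeed, for large $n$ every non-zero element $b$ of the algebra generated by $\mathcal D\cup\{a\}$ is then supported by $\Theta\setminus N(s_n)$. Write $s_n=(v_1,\dots,v_{n^2})$, and choose $p$ such that $b$ meets $q_{v_1,n,p}$. There are rectangles $c\times e\subseteq b$ and $c_1\times e_1\subseteq q_{v_1,n,p}$ that meet, where $c$ involves no node of $N(s_n)$ and $c_1$ involves only nodes of $Z_{v_1}$. Take a point of $c\cap c_1$, and copy its coordinates from $N_{v_1}$ to each $N_{v_r}$ along the given bijections. The new point lies in $c$ and in all the copies of $c_1$. Hence $b\cap\bigcap_rq_{v_r,n,p}\ne0$. At any point $t\in K_J$ of this element,
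\[(\Psi\one_{C_n})(t)\le\sum_{l=1}^n\frac1{n^2}\sum_{r=1}^{n^2}f_{v_r,n,l,r}(t)\le\sum_{l=1}^n\frac1{n^2}\Big(1+\sum_{r=1}^{n^2}f_{v_1,n,l,r}(t)\Big)\le\frac3n.\]
This proves the claim.

It remains to define the sets $\cC_i$ so that \eqref{avoid} can always be achieved. Let $\rho$ be the least cardinal with $2^\rho=\theta$; it is uncountable.

\smallskip
\emph{Case 1: $\chi=\rho^\omega<\theta$.} We take $\Theta=\theta\times\chi^+$, and identify the indices $i<\theta$ with the functions from $\rho$ to $\{0,1\}$. There are $\chi$ countable partial functions $f$ from $\rho$ to $\{0,1\}$. Assign to them pairwise disjoint stationary sets $S_f\subseteq\chi^+$ of ordinals of countable cofinality, and put $S(i)=\bigcup_{f\subseteq i}S_f$. If $J_0\subseteq\theta$ is countable, then some countable $f\subseteq i$ is contained in no $j\in J_0\setminus\{i\}$. Hence the set
\begin{equation}\label{stationary}
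S(i)\setminus\bigcup\{S(j)\colon j\in J_0\setminus\{i\}\}
\end{equation}
is stationary. Let $\cC_i$ consist of the ladders given by those sequences $s$ which \emph{converge} to some $\beta\in S(i)$. By this we mean that all nodes of $s$ lie in $\{i\}\times\beta$ and that, for each $\alpha<\beta$, the entries of $s_n$ lie in $\{i\}\times(\alpha,\beta)$ for all large $n$.

Given $J,i,\mathcal D,\Psi$, take a homogeneous set $H\subseteq\{i\}\times\chi^+$ of size $\chi^+$. We may assume that the projections of the sets $Z_v$ ($v\in H$) to $\theta$ form a $\Delta$-system. Its root $J_0$ is countable and contains $i$. The petals $N_v$ are disjoint, so for each $\alpha<\chi^+$ there is a countably infinite set $H_\alpha\subseteq H$ whose petals miss $J_0\times[0,\alpha]$. Choose $g(\alpha)<\chi^+$ such that these petals lie in $\theta\times g(\alpha)$.

The set \eqref{stationary} contains an ordinal $\beta$ that is closed under $g$. Let $\alpha_n$ increase to $\beta$, and take $s_n$ from $H_{\alpha_n}$. Then $s$ converges to $\beta$, so it defines a ladder in $\cC_i$. Each node occurs in only finitely many $s_n$. Thus \eqref{avoid} holds for every $Z$ that meets only finitely many petals. This covers finite sets, and also sequences defining ladders in $\cC_j$ with $j\notin J_0$, since these meet at most one petal.

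If $j\in J_0\setminus\{i\}$, then a sequence defining a ladder in $\cC_j$ converges to an ordinal other than $\beta$. Its nodes in $\{j\}\times\beta$ are therefore bounded below $\beta$. On the other hand, $N(s_n)\cap(\{j\}\times\chi^+)\subseteq\{j\}\times(\alpha_n,\beta)$. This proves \eqref{avoid}.

\smallskip
\emph{Case 2: $\rho^\omega=\theta$.} If $\sigma<\rho$ is infinite, then $2^\sigma<\rho$, since otherwise $2^\sigma\ge\rho^\omega=\theta$. So $\rho$ is a strong limit cardinal. It has countable cofinality, because $\rho^\omega>\rho$. Choose cardinals $\rho_n=\chi_n^+$ with $\chi_n^\omega=\chi_n$ that increase strictly to $\rho$. We take $\Theta=\theta$.

A \emph{task} consists of an index $i<\theta$, pairwise disjoint sets $H_n\subseteq\rho$ with $|H_n|=\rho_n$, and pairwise disjoint countable sets $N_v\subseteq\Theta$ ($v\in\bigcup_nH_n$) with $v\in N_v$. There are $\theta^\rho=\theta$ tasks; enumerate them by the ordinals $\xi<\theta$.

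For a given task, split $H_n$ into disjoint $n^2$-tuples, indexed by $\prod_{p\le n}\rho_p$. Each element of $\prod_p\rho_p$ determines, through its initial segments, a sequence $s$ of tuples. This gives $\rho^\omega=\theta$ \emph{candidates}, any two of which have only finitely many terms in common. Define $N(s_n)=\bigcup_{v\in s_n}N_v$ as before. If $Z\subseteq\Theta$ is countable, then $N(s_n)$ meets $Z$ for infinitely many $n$ for at most $\fc$ candidates $s$. Indeed, only countably many tuples $u$ have $N(u)\cap Z\ne\emptyset$, and a candidate is determined by any infinite set of its terms.

Since $\fc\cdot|\xi|<\theta$ for $\xi<\theta$, we can choose recursively a candidate $s^\xi$ for the $\xi$th task so that the sets $N^\xi_n=N(s^\xi_n)$, computed in that task, satisfy
\[N^\xi_n\cap\bigcup_pN^\eta_p=\emptyset\quad\text{for all large }n\qquad(\eta<\xi).\]
For $\eta<\xi$, the nodes of $s^\eta$ then miss $N^\xi_n$ for all large $n$. Also, only finitely many nodes of $s^\xi$ lie in the disjoint union $\bigcup_pN^\eta_p$, so the nodes of $s^\xi$ miss $N^\eta_n$ for all large $n$. A finite set misses $N^\xi_n$ for large $n$ by disjointness. Let $\cC_i$ consist of the ladders given by those $s^\xi$ whose task has index $i$.

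Given $J,i,\mathcal D,\Psi$, choose successively homogeneous sets $H_n\subseteq\rho$ of size $\rho_n$ whose petals miss the petals of $H_1,\dots,H_{n-1}$. This requires discarding fewer than $\rho_n$ nodes at stage $n$. The index $i$, the sets $H_n$ and their petals form a task, and the candidate chosen for it satisfies \eqref{avoid}.
\end{proof}

\begin{proposition}\label{noembedding}
Let $J,J'\subseteq\theta$ with $J\not\subseteq J'$. Then $Y_J$ does not embed into any finite power of $Y_{J'}$.
\end{proposition}

\begin{proof}
Suppose that it does. Dominate each coordinate of the embedding as in Lemma~\ref{standard}(iii), and add the resulting operators. This gives a positive operator $\Phi\colon Y_J\to Y_{J'}$ which, after scaling, satisfies
\begin{equation}\label{inf}
\inf\{\|\Phi\one_a\|\colon0\ne a\in\fA_J\}=1.
\end{equation}
Fix a non-zero $G\in\fA_J$ with $\|\Phi\one_G\|\le9/8$, and put $\Psi f=\Phi(\one_Gf)$. For $k<\omega_1$ consider the open set
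\[W_k=\{t\in K_{J'}\colon(\Psi\one_{\{r_k=1\}})(t)>7/8\}.\]
The closures of the sets $\bigcup_{k\ge\alpha}W_k$ are clopen and decrease with $\alpha<\omega_1$. By the countable chain condition they are eventually equal to a single set $W$.

We shall find $U\in\fA_J$ such that
\begin{equation}\label{goal}
G\setminus U\ne0\qquad\text{and}\qquad\Psi\one_U\ge3/8\ \text{ on }W.
\end{equation}
This leads to a contradiction as follows. The element $G\setminus U$ contains a non-zero rectangle, whose second side depends on countably many coordinates. So we can choose $k$ such that $W_k\subseteq W$ and $a=(G\setminus U)\cap\{r_k=1\}\ne0$. Then $\Phi\one_a\le6/8$ on $W$ and $\Phi\one_a\le7/8$ off $W$, contrary to \eqref{inf}.

\smallskip
\emph{Step 1: countably many arrays.} An \emph{array} consists of a countably infinite set $D\subseteq\omega_1$, non-empty clopen sets $c,c_k\subseteq\Omega$, elements $e_k\in\fM(\omega_1)$ and $q_k\in\fA_{J'}$ ($k\in D$), and a number $0<\delta<1$, such that:
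\begin{itemize}
\item the sets $c_k$ depend on pairwise disjoint finite sets of coordinates;
\item $(c\cap c_k)\times e_k\subseteq q_k$ in $\fB$, and $q_k\subseteq W_k$ in $K_{J'}$;
\item $\one_{e_k}$ converges weak$^*$ to a function $\varphi$.
\end{itemize}
The \emph{rectangle of the array} is $c\times E$, where $E=\{\varphi\ge\delta\}$.

Every non-zero $a\in\fA_{J'}$ with $a\subseteq W$ meets, in $\fB$, the rectangle of some array. To see this, note that for uncountably many $k$ there is a non-zero $q_k\in\fA_{J'}$ contained in $a\cap W_k$. Each $q_k$ contains a non-zero rectangle $c'_k\times e_k$, where $c'_k$ is given by prescribing finitely many coordinates. Pass to an uncountable set of indices on which these prescriptions form a $\Delta$-system and agree on the root, and on which $\mu(e_k)\ge2\delta$ for a fixed $\delta>0$. Write $c'_k=c\cap c_k$ according to root and petal. Then pass to a sequence along which $\one_{e_k}$ converges weak$^*$; this is possible because countably many sets depend on countably many coordinates. We obtain an array in which $E$ is non-null and contained in $\bigcup_{k\in D}e_k$. So $c\times E$ meets one of the rectangles $c'_k\times e_k\subseteq a$.

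By the countable chain condition in $\fB$, there is a sequence of arrays, indexed by $j\in\N$, whose rectangles have the same supremum as the rectangles of all arrays. Every $a$ as above meets the rectangle of one of these.

\smallskip
\emph{Step 2: the choice of $U$.} Apply Lemma~\ref{blocks} to the $j$th array, with any admissible finite sets $F_n$, to obtain blocks $I^j_n$. Put $\gamma=1/23$ and
\[V_n=\bigcup_{j\le n}O(I^j_n,\gamma)\quad(n\ge n_0),\qquad V_n=\emptyset\quad(n<n_0).\]
The sequence $V$ is small. We take $n_0$ so large that $\sum_n\mu(V_n)$ is less than the measure of the second side of some non-zero rectangle contained in $G$.

Fix $i\in J\setminus J'$, and let $\mathcal D$ consist of all the elements $q_k$ of the chosen arrays. Apply Lemma~\ref{ladders} to $J'$, $i$, $\mathcal D$ and the restriction of $\Psi$ to $C(\Omega)$. It provides $C\in\cC_i$ and $\Lambda\subseteq\N$. Put $U=U(C,V)$. Then $U\in\fA_J$, and $G\setminus U\ne0$ by the choice of $n_0$.

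\smallskip
\emph{Step 3: the estimate on $W$.} By continuity, it is enough to show that every non-zero $a\in\fA_{J'}$ with $a\subseteq W$ contains a point at which $\Psi\one_U\ge3/8$. Fix $j$ such that $a$ meets the rectangle $c\times E$ of the $j$th array, and use the notation of Step~1 for that array.

Each generator $U(C',V')$ is a supremum in $\fB$ of rectangles with clopen sides. Hence $a$ is a supremum in $\fB$ of elements of the form
\begin{equation}\label{form}
(d\times w)\setminus\bigcup_{s=1}^hU(C^s,V^s),
\end{equation}
where $d,w$ are clopen, the ladders $C^s$ belong to $\bigcup_{i'\in J'}\cC_{i'}$, and the $V^s$ are small. One of these elements meets $c\times E$, so we may assume that $a$ itself has the form \eqref{form}. Choose a non-zero rectangle $c'\times e\subseteq a\cap(c\times E)$, and put
\begin{align*}
d_n&=c'\cap C^1_n\cap\dots\cap C^h_n,\\
w_n&=w\setminus\bigcup\{V^s_p\colon s\le h,\ p\ne n,\ c'\not\subseteq C^s_p\},\\
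w'_n&=w\setminus\bigcup\{V^s_p\colon s\le h,\ p<n,\ c'\not\subseteq C^s_p\}.
\end{align*}
The rectangle $d_n\times w_n$ misses every $(\Omega\setminus C^s_p)\times V^s_p$, so it is contained in $a$. Since $c'\times e\subseteq a$, we also have $e\subseteq w_n\subseteq w'_n$. In particular, $\mu(w'_n\cap E)\ge\mu(e)>0$.

By \eqref{growth}, the set $w'_n$ depends on $o(m_n)$ coordinates and $\mu(w'_n\setminus w_n)=o(\varepsilon_n)$. Applying \eqref{steer} to $w'_n$, we find for all large $n$ a set $I'\subseteq I^j_n$ such that
\[|I^j_n\setminus I'|=o(m_n)\qquad\text{and}\qquad\mu\Big(w_n\cap\bigcap_{k\in I'}e_k\Big)>0.\]
For large $n\in\Lambda$ the set $d_n$ is non-empty, by Lemma~\ref{ladders}(i), and it depends on $O(n^3)$ coordinates. Remove from $I'$ the $O(n^3)$ indices $k$ for which $c_k$ involves one of these coordinates. Then $d_n\cap\bigcap_{k\in I'}c_k\ne\emptyset$. As $d_n\subseteq c$, we conclude that for all large $n\in\Lambda$,
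\[a\cap\bigcap_{k\in I'}q_k\ne0\qquad\text{and}\qquad|I'|\ge(1-\gamma)m_n.\]

By Lemma~\ref{ladders}(ii), we can fix such an $n\ge\max\{j,n_0,24\}$ and a point $t$ of $a\cap\bigcap_{k\in I'}q_k$ with $(\Psi\one_{C_n})(t)\le1/8$. For $k\in I'$ we have $t\in W_k$, so $(\Psi r_k)(t)>2\cdot\frac78-\frac98=\frac58$. For every other $k$ we have $(\Psi r_k)(t)\ge-\frac98$. Since $r_{I^j_n}\le\gamma+\one_{V_n}$, it follows that
\[\tfrac58(1-\gamma)-\tfrac98\gamma\le(\Psi r_{I^j_n})(t)\le\tfrac98\gamma+(\Psi\one_{V_n})(t).\]
Thus $(\Psi\one_{V_n})(t)\ge1/2$. Finally, $\one_U\ge\one_{V_n}-\one_{C_n}$ gives $(\Psi\one_U)(t)\ge3/8$. This proves \eqref{goal}.
\end{proof}

\section{Proofs of Theorems~\ref{ideals}, \ref{complemented} and \ref{many}}

We begin with Theorem~\ref{many}, as the spaces $Y_J$ are needed to count ideals.

\begin{proof}[Proof of Theorem~\ref{many}]
The spaces $Y_J$ are $1$-injective by Lemma~\ref{standard}(i). Let $\{x_\alpha\colon\alpha<\kappa\}$ be dense in $\Omega$. Send a rectangle $c\times e$ to the element of $\fM(\omega_1)^\kappa$ whose $\alpha$th coordinate is $e$ if $x_\alpha\in c$, and $0$ otherwise. This defines an embedding of the free product into the complete algebra $\fM(\omega_1)^\kappa$.

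By Lemma~\ref{standard}(ii) this embedding extends to $\fB$, and each $Y_J$ embeds isometrically into the $\ell_\infty$-sum of $\kappa$ copies of $L_\infty(\{-1,1\}^{\omega_1})$. That sum has a predual of density $\kappa$, so it embeds isometrically into $\ell_\infty(\kappa)$.

If $J\subseteq J'$, then $\fA_J\subseteq\fA_{J'}$, and $Y_J$ embeds into $Y_{J'}$ by the same lemma. The converse follows from Proposition~\ref{noembedding}. We thus have $2^{2^\kappa}$ pairwise non-isomorphic complemented subspaces of $\ell_\infty(\kappa)$. There cannot be more, since $|\ell_\infty(\kappa)|=2^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ideals}]
We use the notation of Proposition~\ref{factor}. By that proposition the sets $\Sg_\tau$ are closed ideals, and $\Sg_{\lambda^+}=\B(X)$. They increase strictly, as $P_\tau\in\Sg_{\tau^+}\setminus\Sg_\tau$ for $\kappa\le\tau\le\lambda$. An operator lies outside $\Sg_\lambda$ exactly when $I_X$ factors through it, so $\Sg_\lambda$ contains every proper ideal. This proves (i).

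Let $\mathscr J$ be a closed ideal that is not contained in $\Sg_\kappa$, and let $\tau>\kappa$ be the least cardinal with $\mathscr J\subseteq\Sg_\tau$. Take $\Lambda\subseteq\lambda$ with $|\Lambda|<\tau$, and put $\sigma=\max\{|\Lambda|,\kappa\}$. Since $\mathscr J\not\subseteq\Sg_\sigma$, the identity of $X_\sigma$ factors through a member of $\mathscr J$. Hence $P_\Lambda\in\mathscr J$. By Proposition~\ref{factor}, each $T\in\Sg_\tau$ is a limit of operators $TP_\Lambda$ with $|\Lambda|<\tau$. Therefore $\mathscr J=\Sg_\tau$. So every closed ideal outside the chain is contained in $\Sg_\kappa$.

Next we bound the number of these ideals from above. Let $T\in\Sg_\kappa\subseteq\Sg_{\kappa^+}$. Using Proposition~\ref{factor} and taking a countable union, we find $\Lambda$ with $|\Lambda|=\kappa$ and $T=TP_\Lambda$. The range of $T$ thus has at most $2^\kappa$ elements, and their supports lie in a single set of cardinality $\sigma=\min\{\lambda,2^\kappa\}$. Relabelling coordinates, we see that $T$ generates the same ideal as an operator $T'$ with $T'=P_\sigma T'P_\kappa$. There are at most $(2^\kappa)^{2^\kappa}=2^{2^\kappa}$ such operators $T'$, and an ideal inside $\Sg_\kappa$ is determined by which of them it contains. Hence there are at most $2^{2^{2^\kappa}}$ such ideals.

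For the lower bound, suppose first that $\kappa=\omega$. Regard the operators of Proposition~\ref{countable} as operators on $X$ by composing them with $P_\omega$. Compressing to the range of $P_\omega$ shows that still none of them lies in the closed ideal generated by the others. Distinct subfamilies therefore generate distinct closed ideals. These $2^{2^{\fc}}$ ideals consist of weakly compact operators, so they lie in $\Sg_\omega$.

Suppose now that $\kappa$ is uncountable, and let $\theta=2^\kappa$. Choose a family $\mathcal F$ of $2^\theta$ subsets of $\theta$ none of which is covered by finitely many of the others. For $J\in\mathcal F$, let $Q_J$ be a projection of $X$ onto a copy of $Y_J$. For $\mathcal G\subseteq\mathcal F$, let $\mathscr J_{\mathcal G}$ be the closed ideal generated by the weakly compact operators and by the $Q_J$ with $J\in\mathcal G$. We claim that $Q_J\notin\mathscr J_{\mathcal G}$ for $J\in\mathcal F\setminus\mathcal G$.

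Otherwise there are $J_1,\dots,J_N\in\mathcal G$, operators $A_l\colon Y_J\to Y_{J_l}$ and $B_l\colon Y_{J_l}\to Y_J$, and a weakly compact operator $S$ on $Y_J$ such that
\[\Big\|I_{Y_J}-S-\sum_{l=1}^NB_lA_l\Big\|<1.\]
Weakly compact operators on $C(K)$-spaces are strictly singular (\cite{pel}), so $\sum_lB_lA_l$ is a Fredholm operator. Hence $y\mapsto(A_ly)_{l\le N}$ is bounded below on a subspace of finite codimension. It follows that $Y_J$ embeds into a finite power of $Y_{J'}$, where $J'=J_1\cup\dots\cup J_N$. As $J\not\subseteq J'$, this contradicts Proposition~\ref{noembedding}.

The ideals $\mathscr J_{\mathcal G}$ are therefore distinct. If $\mathcal G\ne\mathcal F$, then $\mathscr J_{\mathcal G}\subseteq\Sg_\kappa$, because every $Q_J$ factors through $I_{\ell_\infty(\kappa)}$ and so through every operator outside $\Sg_\kappa$. We have found $2^{2^\theta}$ closed ideals between the weakly compact operators and $\Sg_\kappa$. This completes the proof of (ii) and (iii).
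\end{proof}

\begin{proof}[Proof of Theorem~\ref{complemented}]
For $\tau\ge\kappa$, the space $X_\tau$ is isometric to the $\ell_\infty$-sum of countably many copies of itself. By Pe\l czy\'nski's decomposition method, a complemented subspace of $X_\tau$ that contains a complemented copy of $X_\tau$ is isomorphic to $X_\tau$. Note also that if $ATB=I_{X_\tau}$, then $TBA$ is a projection onto a copy of $X_\tau$ inside the range of $T$.

Let $Y$ be complemented in $X$, and let $\tau\ge\kappa$ be the least cardinal such that $Y$ is isomorphic to the range of a projection $Q$ on $X_\tau$. If $\tau=\kappa$, we are done, so let $\tau>\kappa$. If $\|Q-QP_\Lambda\|<1$ for some $\Lambda$ with $|\Lambda|<\tau$, then $QP_\Lambda$ is invertible on the range of $Q$. In that case $Y$ is isomorphic to a complemented subspace of $X_\sigma$, where $\sigma=\max\{|\Lambda|,\kappa\}<\tau$, against the choice of $\tau$. Proposition~\ref{factor}, applied in $X_\tau$, now shows that $I_{X_\tau}$ factors through $Q$. Hence $Y$ is isomorphic to $X_\tau$.

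If $Q$ is a projection on $X$, then $Q$ and $I_X-Q$ cannot both belong to the proper ideal $\Sg_\lambda$. So $I_X$ factors through one of them, and its range is isomorphic to $X$. Thus $X$ is primary. Finally, an isomorphic embedding $T\colon X\to X$ does not belong to $\Sg_\lambda$, so its range contains a complemented copy of $X$. Thus $X$ is complementably homogeneous.
\end{proof}

\end{document}
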